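# The optimal zero-free interval for chromatic polynomials of 3-connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no 3-connected graph has a chromatic root in $(1,\alpha)$, where $\alpha=1.7810\ldots$ is a chromatic root of $K_{3,4}$. This is best possible and settles a conjecture of Jackson. The proof uses a Lorentzian quadratic form attached to vertex cuts of size three. It needs no computer assistance.

## 1. Introduction

Let $P(G,q)$ be the chromatic polynomial of a simple graph $G$. Jackson [5] proved that no graph has a chromatic root in $(1,32/27]$ and that this interval is maximal. Thomassen [11] proved that chromatic roots are dense in $[32/27,\infty)$. The known graphs with roots near $32/27$ have many 2-cuts, which raises the question of what happens for 3-connected graphs.

Let $\alpha=1.7810\ldots$ be the chromatic root of $K_{3,4}$ in $(1,2)$. Jackson [6, Conjecture 5(a)] conjectured the following statement, which we prove.

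**Theorem 1.** *If $G$ is a 3-connected graph on $n$ vertices, then $(-1)^nP(G,q)>0$ for all $q\in(1,\alpha)$.*

Thus $\alpha$ is the smallest non-integer real chromatic root of any 3-connected graph.

**Previous results.** To my knowledge, no interval longer than $(1,32/27]\approx(1,1.185]$ was known for all 3-connected graphs.

- For 3-connected planar graphs, Dong and Jackson [2] obtained $(1,1.2040\ldots]$.
- Graphs with a Hamiltonian path have no roots in $(1,1.295\ldots]$, by Thomassen [12].
- Plane triangulations [1], and graphs with certain vertex orderings [3], have no roots in $(1,2)$.
- Dong and Koh [4] and Perrett [8] found the optimal intervals for several minor-closed classes.

Perrett [8] highlights two conjectures of Dong and Jackson about graphs with restricted 2-cuts. They would give the bounds $5/4$ for 3-connected graphs and about $1.225$ for 3-connected planar graphs. Theorem 1 supersedes both consequences, although it does not address those larger classes.

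Jackson also conjectured that non-bipartite 3-connected graphs have no roots in $(1,2)$. Royle [9] disproved this with a root at $1.9026\ldots$ and asked for the correct endpoint. By Theorem 1, it is at least $\alpha$.

**Method.** We use a minimal counterexample and deletion–contraction, as in [5], together with weighted edges, as in [2,7,10]. There are two new ingredients.

First, gluing along three vertices is a bilinear form of signature $(1,4)$. Its positive cone is self-dual, and it contains the half $K_{3,2}$ of $K_{3,4}$ in its interior exactly when $q<\alpha$. We prove a stronger theorem in which triangles may carry arbitrary elements of this cone. This removes 3-cuts from the problem.

Second, the cone is invariant under certain sign changes. The induction hypothesis therefore bounds the absolute values of contractions that destroy 3-connectivity, even though their signs are unknown.

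## 2. Functions of three vertices

Fix $q\in(1,\alpha)$ and put
$$s=q-1,\qquad \varepsilon=2-q=1-s,\qquad \beta=\tfrac{21}{40},\qquad \eta=\tfrac{39}{50}.$$

### 2.1 Summation

A *function on* a finite set $V$ is a real function of the partitions of $V$. We think of a partition as the pattern of equal colours in a colouring. Define
$$R(f)=\frac{(-1)^{|V|}}{qs}\sum_\pi q(q-1)\cdots(q-|\pi|+1)\,f(\pi).$$
To *sum out* a vertex $v$ is to pass to the following function on $V-v$:
$$(\Sigma_vf)(\pi)=-(q-|\pi|)\,f(\pi\cup\{\{v\}\})-\sum_{C\in\pi}f(\pi\text{ with $v$ added to }C).$$
For large integers $q$ these are signed sums over colourings. By polynomiality, the usual rules hold for every $q$: sums commute, factors not involving $v$ can be taken outside $\Sigma_v$, and $R(\Sigma_vf)=R(f)$.

Let $\delta_{ab}$ indicate that $a$ and $b$ have the same colour, and put
$$E_{ab}=1-\delta_{ab},\qquad B_{ab}(y)=1-(1-y)\delta_{ab}.$$
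For a graph $G$ on $n$ vertices, write
$$R(G)=R\Big(\prod_{ab\in E(G)}E_{ab}\Big)=\frac{(-1)^nP(G,q)}{qs}.$$
Inside $R$, **multiplying by $-\delta_{ab}$ is the same as identifying $a$ and $b$**.

### 2.2 The cone

Write a function on $\{a,b,c\}$ as $F=(D;S_a,S_b,S_c;A)$. Here $D$ is its value when all colours differ, $A$ its value when all agree, and $S_a$ its value when only $b,c$ agree. Multiplication by $B_{bc}(y)$ multiplies $S_a$ and $A$ by $y$. We have
$$\langle F,F'\rangle:=R(FF')=\varepsilon DD'-\sum_iS_iS_i'-AA'/s .$$
Define
$$\mathcal L=\Big\{F:\ D>0,\ \ \sum_iS_i^2+A^2/s\le\varepsilon D^2\Big\},$$
and let $\mathcal L^\circ$ be its interior. By Cauchy–Schwarz,
$$\begin{aligned}F\in\mathcal L^\circ&\iff\langle F,L\rangle>0\text{ for all }L\in\mathcal L,\\ F\in\mathcal L&\iff\langle F,L\rangle>0\text{ for all }L\in\mathcal L^\circ.\end{aligned}\tag{1}$$

Summing out a vertex with neighbours $a,b,c$ gives the number of colours on $\{a,b,c\}$ minus $q$, that is,
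$$Y=(1+\varepsilon;\ \varepsilon,\varepsilon,\varepsilon;\ -s).$$
In particular,
$$R(K_{3,4})=\langle Y^2,Y^2\rangle=\varepsilon^5+\varepsilon^4+7\varepsilon^3+\varepsilon^2+4\varepsilon-1 .$$
This is increasing for $\varepsilon>0$, vanishes at $2-\alpha$, and is negative at $7/32$. Hence
$$\varepsilon>7/32\qquad\text{and}\qquad Y^2\in\mathcal L^\circ.\tag{2}$$

Next, $YB_{ab}(y)\in\mathcal L^\circ$ if and only if $y^2(1-\varepsilon+\varepsilon^2)<\varepsilon(1+\varepsilon^2)$. Therefore
$$YB_{ab}(y)\in\mathcal L^\circ\quad\text{whenever }|y|\le\max(\beta,\sqrt\varepsilon).\tag{3}$$
For $y=\beta$, the right side of the preceding inequality minus the left is increasing in $\varepsilon$, and at $\varepsilon=7/32$ the two sides are $0.2285\ldots$ and $0.2292\ldots$.

A *soft $Y$* is a function $YB_{bc}(y_1)B_{ac}(y_2)B_{ab}(y_3)$ with all $|y_i|\le1$.

Both $\mathcal L$ and $\mathcal L^\circ$ are closed under multiplication by any function with $D>0$ and $|S_i|,|A|\le D$. Examples are soft $Y$'s, members of $\mathcal L$, and $B(y)$ with $|y|\le1$. We call this *absorbing* the factor.

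**Lemma 2.** *Suppose a linear functional is positive on the eight vectors $(1;\sigma_1,\sigma_2,\sigma_3;\sigma_1\sigma_2\sigma_3)$ with $\sigma_i=\pm1$. Then it is positive on $\mathcal L$ and on every soft $Y$.*

*Proof.* Write the functional as $x_0D+m(S_a,S_b,S_c,A)$. Replacing $\sigma$ by $-\sigma$ negates $m$, so $|m|<x_0$ on all eight vectors. Averaging $m^2$ shows that the coefficient vector of $m$ has Euclidean norm less than $x_0$. So the functional is positive whenever $D>0$ and $\sum S_i^2+A^2\le D^2$. This includes $\mathcal L$ and the soft $Y$'s. ∎

We also use the standard orthogonal decomposition of functions of colours. Regard $\Pi_a=-\Sigma_a/q$, which averages over the colour of $a$, as an operator on functions on $\{a,b,c\}$. It is self-adjoint for $\langle\,,\rangle$. Put $\mathcal T_a=I-2\Pi_a$ and $\delta=\delta_{ab}\delta_{ac}$.

**Lemma 3.** *The operators $\mathcal T_a$ and $I-q\Pi_a$ preserve $\mathcal L$ and $\mathcal L^\circ$. A linear functional that is positive on $\big(\prod_{x\in J}\mathcal T_x\big)\delta$ for all $J\subseteq\{a,b,c\}$ is positive on $\mathcal L$.*

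*Proof.* Let $\psi_0=q^{-2}$ and $\psi_a=(\delta_{bc}-1/q)/q$, define $\psi_b,\psi_c$ similarly, and let $\psi=\delta-\psi_0-\sum_i\psi_i$. The operator $\Pi_a$ fixes $\psi_0,\psi_a$ and kills $\psi_b,\psi_c,\psi$. So these five functions are orthogonal. Pairing each with $\delta$ gives
$$q^2\langle\psi,\psi\rangle=\varepsilon,\qquad q^2\langle\psi_a,\psi_a\rangle=-1,\qquad q^2\langle\psi_0,\psi_0\rangle=-1/s.$$
Also $\psi$ has $D=2/q^2>0$. Hence $\mathcal L$ has the same description in the basis $(\psi;\psi_a,\psi_b,\psi_c;\psi_0)$ as in the original coordinates.

The two operators multiply the $\psi_a$- and $\psi_0$-coordinates by $-1$ and by $-s$ respectively. In this basis $\delta=(1;1,1,1;1)$, so Lemma 2 gives the last assertion. ∎

The operator $I-q\Pi_a$ is the effect of attaching an edge $aa'$, summing out $a$, and renaming $a'$ as $a$.

### 2.3 Four vertices

**Lemma 4.** *Place functions on distinct triples of a four-element set, each function being a soft $Y$ or a member of $\mathcal L$. Their product has $R>0$ in each of the following cases.*

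*(a) At least two functions lie in $\mathcal L$, and one of these lies in $\mathcal L^\circ$. If there are only two functions, the product also includes $E$ on the pair contained in neither triple.*

*(b) Three are soft $Y$'s and the fourth lies in $\mathcal L$.*

*(c) Three equal $Y$ and the fourth is $YB(y)$ with $|y|\le1$.*

*Proof.* (a) Suppose first that there are at most three functions. They share a vertex $k$, and the product can be written as
$$F_1(k,x_1,x_2)\,F_2(k,x_2,x_3)\,F_3(k,x_3,x_1),$$
where $F_1,F_2\in\mathcal L$, one of them is in $\mathcal L^\circ$, and possibly $F_3=E_{x_3x_1}$. To a function $F(k,x,y)$ associate
$$\mu=D-S_k,\qquad M=\begin{pmatrix}-A&-\sqrt s\,S_y\\-\sqrt s\,S_x&\varepsilon D-S_k\end{pmatrix}.$$
For integer $q$ and a fixed colour of $k$, the $q\times q$ matrix $-F(k,\cdot,\cdot)$ acts as $M$ on the span of the indicators of that colour and of its complement. It acts as the scalar $\mu$ on the orthogonal complement, which has dimension $q-2$. By polynomiality,
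$$sR=\varepsilon\mu_1\mu_2\mu_3-\operatorname{tr}(M_1M_2M_3).$$
In the same way $s\langle F,F\rangle=\varepsilon\mu^2-\|M\|_2^2$, where $\|\cdot\|_2$ is the Frobenius norm. Consequently:

- If $F\in\mathcal L$, then $\mu>0$ and $\|M\|_2\le\sqrt\varepsilon\,\mu$, strictly if $F\in\mathcal L^\circ$.
- If $F$ is a soft $Y$, then $\mu\ge1$ and $-\langle F,F\rangle\le3\varepsilon^2+s-\varepsilon(1+\varepsilon)^2\le1$, so $\|M\|_2\le\mu$.
- If $F=E_{xy}$, then $\mu=1$ and $M$ is symmetric with eigenvalues $1,-s$.

Thus $|\operatorname{tr}(M_1M_2M_3)|\le\|M_1\|_2\|M_2\|_2\|M_3\|_{\rm op}<\varepsilon\mu_1\mu_2\mu_3$.

With four functions, keep two members of $\mathcal L$ as above and view $R$ as a linear functional of one of the other functions. Each vector of Lemma 2 is a product of factors $B(\pm1)$, which can be moved into the remaining three functions. So Lemma 2 and the three-function case apply.

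(b) Put $\kappa=1+\varepsilon$. Sum out the common vertex of the three soft $Y$'s. By the definition of $\Sigma$, the resulting function $F$ satisfies
$$D\ge\kappa^4-3\varepsilon^2\kappa=1+4\varepsilon+3\varepsilon^2+\varepsilon^3+\varepsilon^4>2,$$
$$|S_i|\le\varepsilon^2(\kappa^2+1)\le\varepsilon D/2,\qquad |A|\le s^3+s\varepsilon^3\le\min(s,0.6).$$
Here we used $D-2\varepsilon(\kappa^2+1)\ge s(1+\varepsilon-\varepsilon^3)$. Hence
$$\langle F,F\rangle\ge4\varepsilon(1-\tfrac34\varepsilon)-0.6>0,$$
so $F\in\mathcal L^\circ$ and (1) applies.

(c) Now the $S_i$ have a common value $S$, and $A=s^3-s\varepsilon^3$. The value $R=\varepsilon\kappa D-\varepsilon(2+y)S+yA$ is affine in $y$. At $y=1$ it is at least $\varepsilon D(1-\varepsilon/2)-s\varepsilon^3>0$. At $y=-1$ it is at least $\varepsilon D(1+\varepsilon/2)-s^3>0.485-0.477>0$. ∎

### 2.4 Decompositions of $Y$

Comparing the five coordinates verifies the identities
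$$Y=E_{ac}E_{bc}+\varepsilon E_{ab}+s(-\delta_{ab}),\tag{4}$$
$$Y=(1+\varepsilon)B_{ab}\big(\tfrac{\varepsilon}{1+\varepsilon}\big)+(-\delta_{ac})B_{ab}(\tfrac12)+(-\delta_{bc})B_{ab}(\tfrac12),\tag{5}$$
$$Y=(\varepsilon+\tfrac13)B_{ab}\big(\tfrac{3\varepsilon-1}{3\varepsilon+1}\big)+\tfrac23B_{ab}(\tfrac12)B_{ac}(-\tfrac12)+(-\delta_{bc})B_{ab}(\tfrac12).\tag{6}$$
All arguments of $B$ here have absolute value at most $1/2<\beta$.

Let $Y^*$ denote $Y$ multiplied by $B(-\eta)$ on any one of the three pairs.

**Lemma 5.** *$Y^*$ is a nonnegative combination of the four functions $B_{ab}(\pm\beta)B_{ac}(\pm\beta)$ and a function $(-\delta_{bc})B_{ab}(y)$ with $|y|\le\beta$.*

*Proof.* Write $Y^*=(D;S_a,S_b,S_c;\eta s)$ and put $C=D-|S_b-S_c|/\beta$. For $\sigma,\tau=\pm1$ let
$$p_{\sigma\tau}=\tfrac14\big(D+\sigma S_c/\beta+\tau S_b/\beta+\sigma\tau C\big).$$
These numbers are nonnegative because $|S_b|,|S_c|\le\beta D$. We have
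$$Y^*=\sum_{\sigma,\tau} p_{\sigma\tau}B_{ab}(\sigma\beta)B_{ac}(\tau\beta)+(D-S_a)(-\delta_{bc})B_{ab}(y),\qquad y=\frac{\beta^2C-\eta s}{D-S_a}.$$
Wherever the factor $B(-\eta)$ lies, $D-S_a\ge\max(1,C)$. So $y\le\beta^2$. Also $y>-\beta$, since
$$\beta^2C-\eta s\ge\beta^2(1+\varepsilon)-\beta(1+\eta)\varepsilon-\eta s=-0.504375+0.121125\,\varepsilon>-\beta.\qquad∎$$

**Lemma 6.** *Both $Y$ and $Y^*$ are nonnegative combinations of functions*
$$[y_1,y_2,y_3]:=B_{bc}(y_1)B_{ac}(y_2)B_{ab}(y_3)=(1;y_1,y_2,y_3;y_1y_2y_3)$$
*in which each $y_i$ lies in $[-\beta,\beta]\cup\{1,-\eta\}$ and at most one equals $-\eta$.*

*Proof.* Put $\theta=7/39$ and $Y_0=(1;\theta,\theta,\theta;-25/39)$. Then $Y=\frac{39}{32}Y_0+(\varepsilon-\frac7{32})[1,1,1]$. So it suffices to treat $Y_0$ and
$$Y_0B_{bc}(-\eta)=(1;-\eta\theta,\theta,\theta;\tfrac12).$$
In each case we give two convex combinations with the correct $S_i$, whose values of $A$ lie on opposite sides of the target.

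For $Y_0$, the first is $[\theta,\theta,\theta]$, which has $A>0$. For the second, let
$$p=\frac{3\theta+\eta+2\beta}{2+2\beta}=0.7765\ldots.$$
Spread weight $p$ equally over the permutations of $[-\eta,1,1]$, and weight $1-p$ equally over those of $[-\eta,-\beta,-\beta]$. Then each $S_i=\theta$, and
$$A=-\eta\big(p+(1-p)\beta^2\big)=-0.6537\ldots<-25/39.$$

For $Y_0B_{bc}(-\eta)$, the first is $[-\eta\theta,\theta,\theta]$, which has $A<0$. For the second, let
$$p=\frac{(2-\eta)\theta+\eta+\beta-1}{2+\eta+\beta}=0.1585\ldots$$
and use the following weights:

- $p$ on $[1,1,1]$;
- $\frac{32}{89}-p$, split equally between $[1,-\eta,-\beta]$ and $[1,-\beta,-\eta]$;
- $\frac{57}{89}$, split equally between $[-\eta,1,-\beta]$ and $[-\eta,-\beta,1]$.

Then $S_a=-\eta\theta$, $S_b=S_c=\theta$, and $A=p+(1-p)\eta\beta=0.5031\ldots>\frac12$. ∎

## 3. Networks

A *network* is a simple 3-connected graph $G$ with a set of triangles, called *cells*, subject to two conditions.

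- Each cell carries a function in $\mathcal L$, and all but at most one of these functions lie in $\mathcal L^\circ$.
- The network is not $K_4$ with exactly one cell. We call this the *forbidden configuration*.

An edge in no cell is *plain* and carries the function $E$. A *triad* is a vertex of degree three that lies in no cell. A *piece* is a cell or a triad. The *base* of a cell is its vertex set, and the base of a triad is its neighbourhood. A piece *covers* the three pairs in its base.

A *marked network* is a network with the following additional data.

- A triad $u$, and one extra factor $B(-\eta)$, called the *mark*, on a pair in the base of $u$.
- Two other pieces, called *guards*, which have different bases and cover two different pairs in the base of $u$, one each.

We require that $u$ and those guards that are triads be pairwise nonadjacent.

The value $R$ of a marked or unmarked network is $R$ of the product of all its factors.

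**Theorem 7.** *Every marked or unmarked network has $R>0$.*

Theorem 1 is the case with no cells and no mark.

Whenever a construction puts a plain edge inside a cell, or two cells on one triple, we absorb one factor in the other. We also use the following fact without comment. Suppose $G$ is 3-connected, $|Z|=3$, and $U$ is a union of components of $G-Z$. Then deleting $U$ and making $Z$ a triangle gives a 3-connected graph, provided at least four vertices remain. Indeed, paths through $U$ can be shortcut.

For the rest of the paper, $G$ is a counterexample to Theorem 7 with the fewest vertices, then the fewest cells, then the fewest edges.

## 4. Structure of a minimal counterexample

Throughout, $X$ denotes a maximal independent set of triads. In the marked case, $X$ must contain $u$ and the guards that are triads. The claims hold for every such $X$.

An *$X$-piece* is a cell or a member of $X$. Its base is disjoint from $X$. Let $H$ be obtained from $G$ by deleting each member of $X$ and making its base a triangle.

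**Claim 1.** *Distinct $X$-pieces have distinct bases, and none of these bases contains a plain edge.*

*Proof.* Otherwise some $v\in X$ has a base $T$ that contains a plain edge or is the base of another $X$-piece. Sum out $v$, and also the other piece if it is a triad. By (2), (3) and absorption, this produces a cell on $T$. If $u$ was summed out, absorb the mark too.

In the marked case, the bases of the two guards survive. So the result has at least four vertices, and has two cells if it has exactly four. It is a smaller network, marked if $u$ survives, with the same value. This is a contradiction.

In the unmarked case we have the same contradiction unless the result is a triangle or the forbidden configuration. In those cases $G$ consists of $T$ and $m\le3$ triads with base $T$.

- If $m=1$, then $G=K_4$ with no cell, and $R=\varepsilon(1+\varepsilon)$.
- If $m\ge2$ and $T$ is a cell with function $L$, then $R=\langle LY^{m-2},Y^2\rangle$.
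- If $m\ge2$ and $T$ contains plain edges, with product $\Phi=\Phi^2$, then $R=\langle\Phi Y^{m-1},\Phi Y\rangle$.
- Otherwise $G=K_{3,3}$, and $R=\varepsilon(1+\varepsilon)^3-3\varepsilon^3+s^2$.

All these values are positive. ∎

In the unmarked case, any independent set of triads extends to a choice of $X$. Hence no triad has a plain edge in its base, and no two pieces have the same base.

**Claim 2.** *Let $|Z|=3$, and partition $V(G)\setminus Z$ into nonempty sets $U_1,U_2$ with no edge between them. Let $F_i$ be the function on $Z$ obtained by summing out $U_i$ from the product of the factors meeting $U_i$.*

*(i) Suppose that $U_1$ is not a single triad and, in the marked case, that $u\in U_2$. Then $F_1\in\mathcal L$. Moreover $F_1\in\mathcal L^\circ$ if every cell meeting $U_1$ has its function in $\mathcal L^\circ$.*

*(ii) In the unmarked case, $U_1$ or $U_2$ is a single triad.*

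*Proof.* Replace $U_2$, together with all factors inside $Z$, by a cell on $Z$ with function $L$. Take any $L\in\mathcal L^\circ$, or any $L\in\mathcal L$ under the additional hypothesis. This gives a smaller network with value $\langle F_1,L\rangle$, so (1) proves (i).

If (ii) fails, then $F_1,F_2\in\mathcal L$ and at least one is in $\mathcal L^\circ$. Absorbing the factors inside $Z$ and applying (1) gives $R>0$. ∎

**Claim 3.** *$H$ is 4-connected. In particular, it has at least five vertices.*

*Proof.* By Claim 1, $H$ is not a triangle, so it is 3-connected.

Suppose $Z$ is a 3-cut of $H$. It gives a partition as in Claim 2 in which both $U_i$ contain vertices of $H$. Neither is a single triad, since such a triad could be added to $X$. So $G$ is marked, and we may assume $u\in U_2$.

If $Z$ is the base of $u$, apply Claim 2(i) to $U_1$ and to $U_2-u$. Absorbing $Y^*$ and applying (1) gives $R>0$. Otherwise replace $U_1$ by a cell on $Z$ carrying $F_1$. If this removes a guard, the pair it covered lies in $Z$, and the new cell takes over as guard. The guards still have different bases, as neither has the base of $u$. We obtain a smaller counterexample.

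It remains to exclude $H=K_4$. There are at least two $X$-pieces, since otherwise a vertex outside their bases could be added to $X$. Since $G$ has minimum degree at least three, if there are exactly two or three $X$-pieces then at least two are cells, and Lemma 4(a) applies. If there are four, then one of (a), (b), (c) of Lemma 4 applies. ∎

**Claim 4.** *In the unmarked case, every vertex of degree three is a triad, and every plain edge has a triad as an end.*

*Proof.* Suppose a vertex of degree three lies in a cell. Claim 2(ii), applied to its neighbourhood, shows that $G$ has five vertices and a triad. This contradicts Claim 3.

Now let $e=xy$ be a plain edge whose ends both have degree at least four. Every 3-cut is the base of a triad, so none contains $e$. Hence $G/e$ is 3-connected.

Suppose $G-e$ has a cut $Z$ of size at most two. It has sides $U\ni x$ and $U'\ni y$, each with at least two vertices. By Claim 2(ii), $U-x$ is a single triad with base $Z\cup\{x\}$. Since $x$ has degree at least four, it has a neighbour in $Z$. The edge to this neighbour is plain or lies in a cell on $Z\cup\{x\}$. Both contradict Claim 1, so $G-e$ is 3-connected.

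Since $R(G)=R(G-e)+R(G/e)$, the contraction must be the forbidden configuration. Then $G=K_5$ by Claim 3, and there are two possibilities.

- There are exactly two cells, $abx$ and $aby$. Then delete and contract an edge from $x$ to the fifth vertex instead.
- There is exactly one cell, with function $L$. Then $R=\langle L,Y(Y+1)\rangle$. For $Y(Y+1)$, each of $S_a^2,S_b^2,S_c^2,A^2/s$ is at most $\varepsilon^2D^2/4$, so $Y(Y+1)\in\mathcal L^\circ$.

In both cases $R>0$. ∎

### Replacing a piece

Let $w$ be a member of $X$, or a cell if $X=\emptyset$, and let $T$ be its base. Form $N$ by removing $w$. For a triad, this means deleting the vertex, and also the mark if $w=u$. For a cell, it means deleting its function and those of its edges that lie in no other cell.

For a function $\phi$ on $T$, let $\ell(\phi)$ be $R$ of $\phi$ times the factors of $N$. A pair in $T$ is *shared* if another piece covers it, and *free* otherwise. Free pairs are nonadjacent in $N$. Every vertex of $T$ has degree at least two in $N$. Call it *thin* if its degree in $N$ is exactly two.

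**Claim 5.** *Form $G'$ from $N$ by joining some pairs of $T$ and identifying at most one free pair. If every thin vertex lies in a joined or identified pair, then $G'$ is 3-connected.*

*Proof.* The set $X'=X\setminus\{w\}$ remains independent in $G'$, and its members have degree three. Every neighbour $p$ of a member of $X'$ has degree at least three in $G'$, for the following reasons.

- If $p$ is the identified vertex and has degree two, then both original vertices are adjacent to that member of $X'$. So the pair was not free.
- If $p$ lies in a cell, it has two neighbours there and a third in $X'$.
- Any other $p\notin T$ could fall below degree three only by being a triad that covers the identified pair.
- Any other $p\in T$ has no $N$-neighbour in $T$, by Claim 1. So it loses no neighbour, and it gains one if it is thin.

Suppose $G'$ has a cut $Z$ with $|Z|\le2$, and choose one with $|Z\cap X'|$ minimal. If $v\in Z\cap X'$, some component of $G'-Z$ contains at most one neighbour of $v$. If it contains none, remove $v$ from $Z$. If it contains one, say $p$, then the component is not $\{p\}$, and we can replace $v$ by $p$. Hence $Z\cap X'=\emptyset$. Each component of $G'-Z$ contains a vertex outside $X'$.

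If $Z$ contains the identified vertex, its preimage is a cut of $H$ of size at most three, which is impossible. So it does not. Each component meets $T$, since otherwise $Z$ is a cut of $H$. Some component therefore contains exactly one of the three original vertices of $T$, say $c$.

Since $Z\cup\{c\}$ is not a cut of $H$, all other vertices of this component lie in $X'$. So the $H$-neighbours of $c$ lie in $Z\cup T$. There are at least four of them, so $|Z|=2$ and $Z\cap T=\emptyset$. In particular, $c$ lies in no joined or identified pair.

Every $X$-piece other than $w$ whose base contains $c$ has base $Z\cup\{c\}$. By Claim 1, there is at most one such piece, and if there is one then no plain edge joins $c$ to $Z$. Thus $c$ is thin, a contradiction. ∎

Call $\phi$ *admissible* if it is a product of factors of the following kinds, and every thin vertex occurs in some factor:

- factors $E$ on pairs of $T$;
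- factors $B(y)$ with $|y|\le\beta$, on distinct pairs covered by other $X$-pieces;
- at most one factor $-\delta_{ab}$, on a free pair.

Given an admissible $\phi$, join the pairs carrying $E$ or $B$ and perform the identification. The graph is 3-connected by Claim 5. Then put each $B(y)$ into an $X$-piece covering its pair. A cell absorbs it. A triad is summed out and becomes a cell, by (3). This proves the following rule.

> **Replacement rule.** Suppose $\phi$ is admissible and $N$ has no mark. Then $\ell(\phi)>0$, unless the construction gives the forbidden configuration. That can happen only if $H=K_5$, a pair is identified, and every member of $X$ is removed.

## 5. The counterexample has a triad

**Claim 6.** *$G$ has a triad.*

*Proof.* Suppose not. Then $G$ is unmarked and 4-connected, and by Claim 4 it has no plain edges. Remove a cell with base $T=\{a,b,c\}$. We show that $\ell$ is positive on $\mathcal L$, which is a contradiction.

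Every vertex of $N$ lies in a cell, so the forbidden configuration cannot arise. Thus $\ell(\phi)>0$ for every admissible $\phi$. This remains true under two operations.

1. We may multiply $\phi$ by $B(-1)$ on a shared pair, since another cell absorbs this factor.
2. We may apply $\mathcal T_x$ at a thin vertex $x$. Such a vertex occurs in exactly one factor of $N$, which is a cell. By self-adjointness we can move $\mathcal T_x$ to that cell, and Lemma 3 applies.

By 4-connectivity, the two $N$-neighbours of a thin vertex lie outside $T$. So both pairs of $T$ containing it are free.

*Case 1: no vertex is thin.* We have
$$\begin{aligned}B_{ab}(-1)&=1+2(-\delta_{ab}),\\ B_{ab}(-1)B_{ac}(-1)&=1+2(-\delta_{ab})E_{ac}+2(-\delta_{ac})E_{ab},\\ B_{ab}(-1)B_{ac}(-1)B_{bc}(-1)&=B_{ab}(-1)B_{ac}(-1)+2(-\delta_{bc}).\end{aligned}$$
Use these identities on free pairs and operation 1 on shared pairs. Then $\ell$ is positive on all eight vectors of Lemma 2, and hence on $\mathcal L$.

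*Case 2: $c$ is thin and $ab$ is shared.* Write
$$\ell(F)=x_0D-x_aS_a-x_bS_b-x_cS_c+tA.$$
For $\sigma=\pm1$, the functional is positive on $(-\delta_{ac})B_{ab}(\sigma)$ and on its image $(2/q-\delta_{ac})B_{ab}(\sigma)$ under $\mathcal T_c$. Hence
$$|t|<x_b,\qquad |x_c-\tfrac\varepsilon2t|<x_0-x_a-\tfrac\varepsilon2x_b.$$
The same holds with $a$ and $b$ exchanged. In particular $x_0>0$. Scale so that $x_0=1$, and assume $x_a\ge x_b$.

Then $|x_c|\le1-x_a$, and $(x_a,x_b)$ lies in the triangle with vertices $(0,0)$, $(1,0)$, $(r,r)$, where $r=2/(2+\varepsilon)$. By convexity,
$$x_a^2+x_b^2+x_c^2+st^2\le x_a^2+(1-x_a)^2+qx_b^2\le\max\Big\{1,\frac{12-4\varepsilon+\varepsilon^2}{(2+\varepsilon)^2}\Big\}<\frac1\varepsilon .$$
The last step uses $(2+\varepsilon)^2-\varepsilon(12-4\varepsilon+\varepsilon^2)=sq^2$. By Cauchy–Schwarz, $\ell$ is positive on $\mathcal L$.

*Case 3: $c$ is thin and all pairs are free.* We first show $\ell(\delta)>0$. This is the value obtained by identifying all of $T$.

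If $G$ has five vertices, the identification leaves three cell functions on one triple, and (1) applies. Otherwise the resulting graph is 3-connected. Indeed, a cut of size at most two would give a cut $T\cup\{z\}$ of $G$. The two neighbours of $c$ outside $T$ are adjacent, so $\{a,b,z\}$ would also be a cut. Every vertex still lies in a cell, so minimality gives $\ell(\delta)>0$.

By Lemma 3 and operation 2, it remains to consider $\big(\prod_{x\in J}\mathcal T_x\big)\delta$ for nonempty sets $J$ of non-thin vertices. If $a$ is not thin, use
$$\mathcal T_a\delta=\delta+\tfrac2q(-\delta_{bc}).$$
If neither $a$ nor $b$ is thin, use
$$\mathcal T_a\mathcal T_b\delta=\delta+\tfrac2{q^2}(E_{ac}+E_{bc})+\tfrac{2s}{q^2}\big((-\delta_{ac})+(-\delta_{bc})\big).$$
In each case all terms other than $\delta$ are admissible. ∎

## 6. Eliminating triads

In the unmarked case, a triad and the triads covering its pairs are pairwise nonadjacent. Indeed, any two of them have a common neighbour, so adjacency would contradict Claim 1. When removing a triad, we therefore choose $X$ to contain all of them.

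**Claim 7.** *In the unmarked case, if a triad has a free pair, then all its neighbours have degree three.*

*Proof.* Let $v$ be such a triad, with base $T=\{a,b,c\}$, and suppose $c$ is not thin. If $ab$ is free, use (4). Otherwise we may assume $bc$ is free. Then use (5) if $ac$ is free, and (6) if it is shared. All terms are admissible, so $R=\ell(Y)>0$ unless some term gives the forbidden configuration.

In that event $H=K_5$, with vertex set $T\cup\{z,z'\}$. Either $X=\{v\}$, or $X=\{v,w\}$ where $w$ covers $ab$ and is summed out.

Suppose $X=\{v\}$. Then $z,z'$ have degree four in $G$, so by Claim 4 they lie in a cell $\{x,z,z'\}$ with $x\in T$. By Claim 4 again, $x$ has degree at least four, so it has a neighbour $x'\in T$. By Claim 1, the edge $xx'$ lies in a cell. These two cells remain distinct after the identification, a contradiction.

Suppose $X=\{v,w\}$, and let $w$ have base $\{a,b,z\}$. The only cell of the result is on this base. So $z'$ lies in no cell, and it has degree four in $G$. By Claim 4, its neighbour $c$ is a triad. This contradicts the choice of $c$. ∎

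**Claim 8.** *In the marked case, all three pairs in the base of $u$ are shared.*

*Proof.* Suppose the guards cover $ab$ and $ac$, and $bc$ is free. Remove $u$. All functions in Lemma 5 are admissible, so $R=\ell(Y^*)>0$ unless the term
$$(-\delta_{bc})B_{ab}(y)=(-\delta_{bc})B_{ac}(y)$$
gives the forbidden configuration.

Put $B(y)$ into a guard that is a cell, if there is one. A member of $X$ then survives unless both guards are cells. So the forbidden configuration arises only when $X=\{u\}$, $H=K_5$, and the only cells are $\{a,b,z\}$ and $\{a,c,z\}$.

In that case, summing out the fifth vertex of $H$ gives $Y(b,c,z)+E_{ab}E_{ac}E_{az}$. Both resulting contributions to $R$ are positive by Lemma 4(a). ∎

**Claim 9.** *$G$ is unmarked, and every triad has a free pair.*

*Proof.* Suppose not. Then there is a triad $u$, the marked one if $G$ is marked, all of whose pairs are shared. Let its base be $T=\{a,b,c\}$.

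Choose other pieces $w_{ab},w_{ac},w_{bc}$ covering its pairs, including the guards in the marked case. By Claim 1, $u$ and the triads among these pieces are pairwise nonadjacent, as any two have a common neighbour. Choose $X$ to contain them. The four bases are then distinct.

**Step 1.** *If $w_{ab}$ is a triad with base $\{a,b,z\}$ and $b$ has degree at least four, then another piece covers $az$.* The same holds for every permutation of $a,b,c$.

In the unmarked case this follows from Claim 7. In the marked case, suppose $az$ is free. Remove $w_{ab}$ and use (4) in the form
$$Y=E_{ab}E_{bz}+\varepsilon E_{az}+s(-\delta_{az}).$$
By Claim 5, each term gives a 3-connected graph. Each is a smaller marked network with guards $w_{ac},w_{bc}$. Their bases remain different, because only the second contains $b$. So $R>0$, a contradiction.

From now on, $\ell$ refers to the removal of $u$.

**Step 2.** *No vertex of $T$ is thin.*

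Suppose $a$ has degree three in $G$. Then $w_{ab},w_{ac}$ are triads, with bases $\{a,b,z\}$ and $\{a,c,z'\}$. Since $a$ has degree at least four in $H$, we have $z\ne z'$. So no other piece covers $az$ or $az'$. By Step 1, $b$ and $c$ also have degree three.

It follows that $w_{bc}$ is a triad with base $\{b,c,z''\}$, and that $z,z',z''$ are distinct. These three vertices cannot form a cut of $H$, so $V(H)=T\cup\{z,z',z''\}$. They form a triangle in $H$, by minimum degree. They are not the base of a member of $X$, since by Claim 1 they would then have degree two in $G$. Thus they form a cell or a plain triangle of $G$, and in either case carry a function in $\mathcal L$.

The cut $\{w_{ab},w_{ac},w_{bc}\}$ and Claim 2(ii) show that $G$ is marked. By Lemma 3, summing out $z,z',z''$ gives a function $L\in\mathcal L$ on this cut. For $|y|\le\beta$, summing out $a,b,c$ gives
$$\ell\big((-\delta_{bc})B_{ab}(y)\big)=(1+\varepsilon-y)\,\big\langle L,\;YB_{w_{ab}w_{ac}}(y')\big\rangle,\qquad y'=\frac{\varepsilon-y}{1+\varepsilon-y}.$$
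If $\varepsilon\le\frac12$, then $-0.45<y'<0.51$. Otherwise $|y'|<0.61<\sqrt\varepsilon$. So this value is positive by (3).

Also $\ell(B_{ab}(\pm\beta)B_{ac}(\pm\beta))>0$ by the replacement rule. Lemma 5 now gives $R>0$, a contradiction.

**Step 3.** *$\ell$ is positive on every function in Lemma 6.*

A function with no factor $B(-\eta)$ is admissible by Step 2. It involves no identification, so the replacement rule applies.

Now suppose the function contains $B_{ab}(-\eta)$, and form the smaller network given by its other factors. If $w_{ab}$ is a cell, it absorbs $B_{ab}(-\eta)$. Otherwise let $w_{ab}$ have base $\{a,b,z\}$. We make it the marked triad, with mark $B_{ab}(-\eta)$.

By Steps 1 and 2, other pieces $g,g'$ of $G$ cover $az,bz$ respectively. Neither is $u$. Their bases differ, because Claim 1 and the maximality of $X$ exclude a second piece with base $\{a,b,z\}$. We check that they can serve as guards.

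An $X$-piece other than $u$ survives as a cell or as a member of $X$. So it suffices, by symmetry, to consider the case where $g$ is a triad outside $X$. By maximality, its base is $\{a,z,v\}$ for some $v\in X$. By Claim 1, the base of $v$ contains neither $a$ nor $z$. Hence $v$ is none of $u,w_{ab},w_{ac},g'$.

Suppose $v=w_{bc}$. Its base is then $\{b,c,g\}$, so by Step 1 other pieces cover $bg$ and $cg$. These pieces are triads adjacent to $g$. Since $a$ is not a triad, both equal $z$. But then $z$ has the four neighbours $b,c,g,w_{ab}$, a contradiction.

Thus $g$ remains a triad, and it is adjacent to neither $w_{ab}$ nor $g'$. We have a smaller marked network, and its value is positive.

By Step 3 and Lemma 6, both $\ell(Y)$ and $\ell(Y^*)$ are positive. This contradiction proves Claim 9. ∎

## 7. The cubic case

By Claims 4, 6, 7 and 9, $G$ has a triad and every neighbour of a triad is a triad. So $G$ is a cubic graph with no cells and no mark. By Claim 1, it has no triangle, and no two vertices have the same neighbourhood. In particular, it has at least eight vertices. Moreover:

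$$\text{Every edge cut with at least two vertices on each side has at least four edges.}\tag{7}$$

For a side with two, three or four vertices, this follows from triangle-freeness. If both sides are larger, the ends of a smaller cut on one side would contradict 3-connectivity or Claim 2(ii).

**Choice of an edge.** A pair of neighbours $a,b$ of a vertex $v$ is shared exactly when the path $avb$ lies on a 4-cycle. We claim that there is an edge $vw$, where $v$ has further neighbours $a,b$ and $w$ has further neighbours $c,d$, such that $ab$ and $cd$ are both free.

If some edge lies on two 4-cycles, choose it. Two pairs at each end are shared, so the third is free by Claim 9. Otherwise the 4-cycles are vertex-disjoint. Choose an edge of one, or any edge if there is none.

The contraction $G/vw$ is 3-connected, because no 3-cut contains an edge. Summing out a vertex with just the two neighbours $a,b$ gives $\varepsilon E_{ab}+s(-\delta_{ab})$. Hence $R(G)-R(G/vw)$ is a positive combination of four values $R(K)$. Here $K$ is obtained from $G-v-w$ by either joining or identifying each of the pairs $ab$ and $cd$. It suffices to prove $R(K)>0$ for each such $K$.

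If $K$ is 3-connected, this follows from minimality. Otherwise take a cut of $K$ of size at most two, and let $Z$ be its preimage in $G$. Divide the other vertices of $K$ into two nonempty sides with no edge between them. Neither of the pairs $ab$, $cd$ meets both sides.

*Case 1: $Z$ contains neither pair.* Then $|Z|\le2$. Put $v$ on the side meeting $\{a,b\}$ and $w$ on the side meeting $\{c,d\}$. These sides differ, since $G$ is 3-connected. Add the vertices of $Z$ one at a time, each to a side containing at least half of its already placed neighbours. This gives an edge cut of size at most three, contradicting (7).

*Case 2: $Z$ contains exactly one pair, say $ab$.* Then $|Z|\le3$. Put $v,w$ on the side meeting $\{c,d\}$. By Claim 2(ii), the other side is a triad covering $ab$. This contradicts the choice of $vw$.

*Case 3: $Z=\{a,b,c,d\}$.* Both pairs have been identified, to vertices $p,p'$ say. Every component of $G-Z-v-w$ is adjacent to all four vertices of $Z$. Otherwise, by Claim 2(ii), it would be a triad covering $ab$ or $cd$.

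Since $G$ is cubic, there are exactly two components $C_1,C_2$, each has exactly one edge to each vertex of $Z$, and $Z$ is independent. Let $J_i$ be the subgraph of $K$ induced by $C_i\cup\{p,p'\}$, with the edge $e=pp'$ added. Addition–contraction and factorisation over complete cutsets give
$$R(K)=R(J_1)R(J_2)+s\,R(J_1/e)R(J_2/e).\tag{8}$$

If $C_i$ has a bridge, each side of the bridge is left by exactly three edges of $G$. By (7), $C_i=K_2$. Since $ab$ and $cd$ are free, $J_i=K_4$ and $J_i/e=K_3$. Both have $R>0$.

Otherwise $C_i$ is bridgeless and has maximum degree at most three. So it is 2-connected, and its four outgoing edges have distinct ends in $C_i$. Then $J_i$ and $J_i/e$ are 3-connected. Indeed, a cut of size at most two inside $C_i$ would be a cut of $G$, and any other such cut is excluded by the 2-connectivity of $C_i$. Both graphs have $R>0$ by minimality.

So (8) is positive, and therefore $R(G)>0$. This final contradiction proves Theorem 7, and with it Theorem 1. ∎
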